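\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}

\title{How far does Erd\H{o}s's degeneracy conjecture fail?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured that $\ex(n,H)=O(n^{2-1/r})$ for every $r$-degenerate bipartite graph $H$. A recent counterexample of OpenAI exceeds this exponent by a small amount when $r=2$. We show that the conjecture fails by a full unit of degeneracy. For all $r\ge2$ and $\eta>0$ there are $r$-degenerate bipartite graphs, of arbitrarily large girth, with $\ex(n,H)\ge n^{2-1/(r+1)-\eta}$ for large $n$. In particular, $2$-degenerate graphs can have exponents arbitrarily close to $5/3$.

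Our examples have three layers, and we prove the matching upper bound $O(n^{2-1/(r+1)})$ for all three-layer graphs. For graded $r$-degenerate graphs with any number of layers we prove the bound $O(n^{2-1/(r+2)})$, improving the Alon--Krivelevich--Sudakov bound $O(n^{2-1/(4r)})$. It follows that the $d$-dimensional grid has Tur\'an number $O(n^{2-1/(d+2)})$, an asymptotic form of a conjecture of Brada\v{c}, Janzer, Sudakov and Tomon.
\end{abstract}

\section{Introduction}

The Tur\'an number $\ex(n,H)$ is the largest number of edges in an $H$-free graph on $n$ vertices. A graph is \emph{$r$-degenerate} if each of its subgraphs has a vertex of degree at most $r$. In 1966 Erd\H{o}s \cite{Erd} conjectured that every $r$-degenerate bipartite graph $H$ satisfies
\begin{equation}\label{eq:erdos}
\ex(n,H)=O(n^{2-1/r}).
\end{equation}

\subsection*{Previous results}

F\"uredi \cite{Fur} proved \eqref{eq:erdos} when all degrees on one side of $H$ are at most $r$. This is tight for $K_{r,t}$ with $t$ large \cite{KRS}. Alon, Krivelevich and Sudakov \cite{AKS} gave another proof, and showed that every $r$-degenerate bipartite graph satisfies $\ex(n,H)=O(n^{2-1/(4r)})$.

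The bound \eqref{eq:erdos} is also known for $r$-degenerate blow-ups of trees \cite{GJN} and for tree-degenerate graphs \cite{JL}. Brada\v{c}, Janzer, Sudakov and Tomon \cite{BJST} proved it for the two-dimensional grid; see also \cite{GJLX}. They conjectured it for Cartesian products of two trees and for grids of every dimension. Wang and Yang \cite{WY} recently proved the first of these conjectures, by establishing \eqref{eq:erdos} for a class that they call star-flip graphs. For large grids of dimension $d\ge3$, the best bound we know of is $O(n^{2-1/(2d)})$, which follows from F\"uredi's theorem.

In 2026 OpenAI \cite{OAI} disproved Erd\H{o}s's conjecture. Using a randomly sampled Hamming-distance graph as the host, they found a $2$-degenerate bipartite $H$ with $\ex(n,H)=\Omega(n^{3/2+\varepsilon})$ for a small $\varepsilon>0$.\footnote{We also recall an informal announcement extending that construction to all $r$, with a gain of $c/r^2$ in the exponent for a small constant $c$, but we have no reference for it. The gain in Theorem~\ref{thm:lower} is $1/(r(r+1))-\eta$.} This leaves open whether \eqref{eq:erdos} fails only slightly, and what should replace it.

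\subsection*{New results}

An \emph{$r$-layering} of $H$ is a partition of $V(H)$ into independent sets $V_0,\dots,V_L$ such that each $v\in V_i$ has at most $r$ neighbours in $V_0\cup\dots\cup V_{i-1}$. We call these neighbours the \emph{parents} of $v$, and write $P(v)$ for the set of them. A graph is $r$-degenerate if and only if it has an $r$-layering. F\"uredi's theorem is the case of two layers. A layering is \emph{graded} if every edge joins consecutive layers.

\begin{theorem}\label{thm:lower}
For all integers $r\ge2$, $g\ge3$ and every $\eta>0$, there is an $r$-degenerate bipartite graph $H$ of girth greater than $g$ such that
\[
\ex(n,H)\ge n^{2-\frac1{r+1}-\eta}
\]
for all sufficiently large $n$. Moreover, $H$ has a graded $r$-layering with three layers.
\end{theorem}

Thus $r$-degenerate graphs come arbitrarily close to the exponent that Erd\H{o}s predicted for $(r+1)$-degenerate graphs. For $r=2$ the exponent is $5/3-\eta$. The girth statement contrasts with the theorem of Conlon and Lee \cite{CL} that a $C_4$-free bipartite graph with degrees at most $2$ on one side has exponent strictly below $3/2$.

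Without the girth requirement, the example is simple. Take many disjoint copies of $K_{r,D}$, and let $W$ be the union of their parts of size $D$. Then give each pair of vertices of $W$ a new common neighbour.

Theorem~\ref{thm:lower} is best possible for three layers, whether or not the layering is graded.

\begin{theorem}\label{thm:three}
Let $r\ge1$. If a bipartite graph $H$ on $h$ vertices has an $r$-layering with three layers, then
\[
\ex(n,H)\le h^2\,n^{2-\frac1{r+1}}.
\]
\end{theorem}

For graded layerings, any number of further layers costs at most one more unit.

\begin{theorem}\label{thm:graded}
Let $r\ge1$. If a graph $H$ on $h$ vertices has a graded $r$-layering, with any number of layers, then
\[
\ex(n,H)\le h^2\,n^{2-\frac1{r+2}}.
\]
\end{theorem}

This covers, for example, the Hasse diagram of any finite graded poset in which each element covers at most $r$ others. It also covers Cartesian products of $d$ trees. Indeed, root each tree and layer the product by the sum of the depths of the coordinates. This is a graded $d$-layering.

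\begin{corollary}\label{cor:grid}
Every Cartesian product of $d$ trees, and in particular the grid $[t]^d$, has Tur\'an number $O(n^{2-1/(d+2)})$.
\end{corollary}

The exponent conjectured in \cite{BJST} for $[t]^d$ is $2-1/d$, and the probabilistic lower bound given there approaches this value as $t\to\infty$. Corollary~\ref{cor:grid} therefore determines the exponent of large $d$-dimensional grids as $2-1/d+O(1/d^2)$.

The table shows what is now known, for $r\ge2$, about the supremum of $\limsup_n\log\ex(n,H)/\log n$ over each class of bipartite graphs.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l|l}
\text{type of $r$-layering}&\text{lower bound}&\text{upper bound}\\ \hline
\text{two layers}&2-\frac1r\quad\text{\cite{KRS}}&2-\frac1r\quad\text{\cite{Fur}}\\
\text{three layers}&2-\frac1{r+1}\quad\text{(new)}&2-\frac1{r+1}\quad\text{(new)}\\
\text{graded}&2-\frac1{r+1}\quad\text{(new)}&2-\frac1{r+2}\quad\text{(new)}\\
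\text{arbitrary}&2-\frac1{r+1}\quad\text{(new)}&2-\frac1{4r}\quad\text{\cite{AKS}}
\end{array}
\]
We do not improve the upper bound in the last row, and the exact grid conjecture remains open for $d\ge3$.

\subsection*{Methods}

Our host graph is a random sample from a tensor power of a fixed graph. Conlon, Lee and Sidorenko \cite{CLS} used this kind of construction for hypergraph Tur\'an numbers, and the host in \cite{OAI} is also sampled from a product space. Our base graph is quasirandom of density $1/2$, but its vertices come in pairs that have no common neighbour. A set in which every two vertices have a common neighbour is therefore confined to half of the base graph. This costs each vertex of the set as much as one extra edge would.

The upper bounds use conditional resampling, a device from work on Sidorenko's conjecture \cite{CKLL}. Related random embeddings appear in \cite{GJN,WY}. Our new step is to run a random walk $z_0,z_1,\dots$ alongside the embedding, and to embed the whole of $V_i$ as resampled copies of $z_i$. When $H$ is a path, the walk and the image of $H$ form a ladder, the building block of \cite{BJST}. The point is that $z_i$ is chosen \emph{after} the layers up to $V_{i-2}$ have been embedded. Those layers then reveal nothing about $z_i$ beyond what $z_{i-1}$ does, so losses do not accumulate from layer to layer.

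All proofs are self-contained.

\section{The lower bound}

\subsection{Labels and the host graph}

Let $N$ be a power of $2$. Let $M$ be the $N\times N$ matrix with entries $M_{ij}=(-1)^{\langle i,j\rangle}$, where $[N]$ is identified with a vector space $\mathbb F_2^{\log_2N}$. The matrix $M$ is symmetric and $M^2=NI$, so its operator norm is $\sqrt N$.

A \emph{label} is an element of $\Sigma=[N]\times\{\pm1\}$. Labels $(i,\alpha)$ and $(j,\beta)$ are \emph{compatible} if $\alpha\beta M_{ij}=1$. The labels $(i,1)$ and $(i,-1)$ are \emph{opposite}. We use two immediate facts.
\begin{itemize}
\item Two independent uniform labels are compatible with probability $1/2$.
\item No label is compatible with both members of an opposite pair.
\end{itemize}

Let $J$ be a graph with at least one edge, and let $\Gamma$ be a graph on a subset of $V(J)$. Define $H(J,\Gamma)$ by starting from $J$ and adding, for each edge $uv$ of $\Gamma$, a new vertex adjacent to exactly $u$ and $v$. Call a labelling $V(J)\to\Sigma$ \emph{valid} if the ends of every edge of $J$ have compatible labels, and no edge of $\Gamma$ has opposite labels at its ends.

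\begin{lemma}\label{lem:host}
Suppose that $J$ has $\ell$ vertices, and that a uniformly random labelling is valid with probability at most $2^{-\lambda}$, where $\lambda>0$. Then for all $n\ge2$,
\[
\ex(n,H(J,\Gamma))\ge\frac12\binom n2 n^{-\ell/\lambda}-1.
\]
\end{lemma}

\begin{proof}
Let $k=\lceil(\ell/\lambda)\log_2n\rceil$, and choose independent uniformly random maps $\xi_1,\dots,\xi_k:[n]\to\Sigma$. Form a graph $G$ on $[n]$ by joining distinct vertices $x,y$ if $\xi_t(x)$ and $\xi_t(y)$ are compatible for every $t$. Then
\[
\E\,e(G)=\binom n2 2^{-k}\ge\frac12\binom n2n^{-\ell/\lambda}.
\]

Call an injection $\psi:V(J)\to[n]$ \emph{dangerous} if $\xi_t\circ\psi$ is valid for every $t$. For a fixed injection these $k$ labellings are independent and uniform. Hence the expected number of dangerous injections is at most $n^\ell2^{-\lambda k}\le1$. Each dangerous injection is an embedding of $J$ in $G$. Delete one edge from the image of each, and call the resulting graph $G'$. Then $\E\,e(G')\ge\E\,e(G)-1$.

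Suppose that $H(J,\Gamma)$ embeds in $G'$, and let $\psi$ be the restriction of the embedding to $V(J)$. If $uv\in E(\Gamma)$, then $\psi(u)$ and $\psi(v)$ have a common neighbour in $G$, so no $\xi_t$ gives them opposite labels. Thus $\psi$ is dangerous, and one of the edges of its image was deleted. This contradiction shows that $G'$ is always $H(J,\Gamma)$-free.
\end{proof}

From now on, $F$ is a bipartite graph with parts $A$ and $B$, and we put
\[
e=e(F)\ge1,\qquad b=|B|,\qquad N=4^e.
\]
For a function $\sigma:[N]\to\{\pm1\}$, let $S_\sigma=\{(j,\sigma(j)):j\in[N]\}$. A set of labels contains no opposite pair if and only if it is contained in some $S_\sigma$.

\begin{lemma}\label{lem:count}
Fix $\sigma$, and label $V(F)$ uniformly at random. The probability that the ends of every edge have compatible labels and every vertex of $B$ has its label in $S_\sigma$ is at most $2^{1-e-b}$.
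\end{lemma}

\begin{proof}
All labels on $B$ lie in $S_\sigma$ with probability $2^{-b}$. Condition on this event. Write the labels as $(i_x,\alpha_x)$ for $x\in A$ and $(j_y,\sigma(j_y))$ for $y\in B$. The variables $i_x,\alpha_x,j_y$ are independent and uniform. The conditional probability that all edges are compatible is
\begin{equation}\label{eq:expand}
\E\prod_{xy\in E(F)}\frac{1+\alpha_x\sigma(j_y)M_{i_xj_y}}2
=2^{-e}\sum_{E'\subseteq E(F)}\E\prod_{xy\in E'}\alpha_x\sigma(j_y)M_{i_xj_y}.
\end{equation}
The empty set contributes $1$ to the sum. If $E'$ is nonempty, choose an edge $xy\in E'$ and fix all variables except $i_x$ and $j_y$. No other edge involves both of these variables. So the product has the form $f(i_x)f'(j_y)M_{i_xj_y}$, where $f$ and $f'$ take values $\pm1$. Its mean has absolute value
\[
N^{-2}|f^{\mathsf T}Mf'|\le N^{-2}\cdot\sqrt N\cdot\sqrt N\cdot\sqrt N=2^{-e}.
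\]
Hence the right-hand side of \eqref{eq:expand} is at most $2^{-e}(1+2^e\cdot2^{-e})=2^{1-e}$.
\end{proof}

\subsection{An explicit example}

\begin{proposition}\label{prop:explicit}
Suppose that $e+b>2$. Let $J$ consist of $N=4^e$ disjoint copies of $F$, and let $\Gamma$ be the complete graph on the union $W$ of the copies of $B$. Then
\[
\ex(n,H(J,\Gamma))=\Omega\Big(n^{2-\frac{|V(F)|}{e+b-2}}\Big).
\]
\end{proposition}

\begin{proof}
In a valid labelling, all labels on $W$ lie in a single set $S_\sigma$. There are $2^N$ choices of $\sigma$, and the $N$ copies of $F$ are labelled independently. By Lemma~\ref{lem:count}, a random labelling is valid with probability at most
\[
2^N\,(2^{1-e-b})^N=2^{-(e+b-2)N}.
\]
Apply Lemma~\ref{lem:host} with $\ell=|V(F)|N$ and $\lambda=(e+b-2)N$.
\end{proof}

Take $F=K_{r,D}$ with $|B|=D$ and $r\ge2$. Let $V_0$ be the union of the copies of $A$, let $V_1=W$, and let $V_2$ be the set of added vertices. This is a graded $r$-layering of $H=H(J,\Gamma)$, and
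\[
\ex(n,H)=\Omega\Big(n^{2-\frac{D+r}{(r+1)D-2}}\Big).
\]
This contradicts \eqref{eq:erdos} as soon as $D>r^2+2$. Taking $D$ large proves Theorem~\ref{thm:lower}, apart from the girth condition.

\subsection{Large girth}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We replace $K_{r,D}$ and the complete graph $\Gamma$ by sparse random graphs.

\medskip\noindent\emph{Choice of $F$.}
Fix a large constant $K$, and let $A$ be a set of size $a$, where $a\to\infty$. Select each $r$-subset of $A$ independently with probability $2Ka/\binom ar$. Consider the incidence graph between $A$ and the selected sets. For fixed $j\ge2$ there are $O(a^j\cdot a^{(r-2)j})$ potential cycles of length $2j$, and each is present with probability $O(a^{(1-r)j})$. So the expected number of cycles of length at most $g$ is $O(1)$. Delete one selected set from each such cycle. With probability tending to $1$, at least $Ka$ sets remain.

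We obtain a bipartite graph $F$ of girth greater than $g$, with parts $A$ and $B$, in which $b=|B|\ge K|A|$ and every vertex of $B$ has degree $r$. Taking $K$ large, we may fix $F$ so that $e+b>4$ and
\begin{equation}\label{eq:F}
\frac{|V(F)|}{e+b-4}\le\frac{(1+1/K)b}{(r+1)b-4}<\frac1{r+1}+\eta.
\end{equation}

\medskip\noindent\emph{Choice of $\Gamma$.}
Put $N=4^e$ and $\gamma=1/(N(e+b))$. Let $J$ consist of $m$ disjoint copies of $F$, where $m\ge N$ is large. Let $W$ be the union of the copies of $B$. We claim that there is a graph $\Gamma$ on $W$ such that
\begin{enumerate}
\item[(a)] $J\cup\Gamma$ has girth greater than $g$;
\item[(b)] any two disjoint subsets of $W$ of size at least $\gamma m$ are joined by an edge of $\Gamma$.
\end{enumerate}

Start with a random graph on $W$ with edge probability $16b/(\gamma^2m)$. For two sets as in (b), the expected number of edges between them is at least $16bm$. By Chernoff's bound, there are fewer than $8bm$ with probability at most $\exp(-2bm)$. There are at most $3^{bm}$ pairs of disjoint sets. So with probability tending to $1$, every pair as in (b) is joined by at least $8bm$ edges.

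A cycle of length at most $g$ in the union with $J$ uses $j\ge1$ random edges. Removing them leaves $j$ paths in $J$, some possibly single vertices, and each path can be chosen in $O(m)$ ways. Hence the expected number of such cycles is $\sum_{j\le g}O(m^j)\,O(m^{-j})=O(1)$. With probability tending to $1$ there are fewer than $m$ of them. Deleting one of the random edges from each gives (a) and (b).

\medskip\noindent\emph{The graph $H$.}
Let $H=H(J,\Gamma)$. It is obtained from $J\cup\Gamma$ by subdividing the edges of $\Gamma$, so its girth exceeds $g$. As before, the copies of $A$, the set $W$ and the added vertices form a graded $r$-layering with three layers. In particular $H$ is bipartite and $r$-degenerate.

Consider a valid labelling. By (b), for each $j\in[N]$ at least one of the labels $(j,1)$ and $(j,-1)$ is used fewer than $\gamma m$ times on $W$. Hence there is a $\sigma$ such that at most $N\gamma m=m/(e+b)$ vertices of $W$ have labels outside $S_\sigma$. For this $\sigma$, the event of Lemma~\ref{lem:count} holds in at least $m-m/(e+b)$ copies of $F$. Take a union bound over $\sigma$ and over this set of copies. A random labelling is valid with probability at most
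\[
2^N\cdot2^m\cdot2^{(1-e-b)(m-m/(e+b))}\le2^{-(e+b-4)m}.
\]
Now apply Lemma~\ref{lem:host} with $\ell=|V(F)|m$ and $\lambda=(e+b-4)m$. By \eqref{eq:F}, it gives $\ex(n,H)\ge n^{2-1/(r+1)-\eta}$ for all large $n$.
\end{proof}

\section{Resampling lemmas}\label{sec:tools}

A graph with $n$ vertices and $pn^2>0$ edges has a nonempty subgraph of minimum degree at least $pn$. In this section and the next, $G$ is such a subgraph. Thus
\[
|V(G)|\le n,\qquad \delta(G)\ge pn,\qquad 0<p\le1.
\]
We write $N(x)$ for the neighbourhood of $x$ in $G$, and $d(x)$ for its degree. Fix $r\ge1$ and put $s=1/(r+1)$.

All random variables take finitely many values. We write $\PP[X\mid Y]$ for the positive random variable that equals $\PP(X=x\mid Y=y)$ on the event $\{X=x,Y=y\}$. If $q(x\mid y)\ge0$ and $\sum_xq(x\mid y)\le1$ for every $y$, then
\begin{equation}\label{eq:ratio}
\E\,\frac{q(X\mid Y)}{\PP[X\mid Y]}\le\sum_y\PP(Y=y)\sum_xq(x\mid y)\le1.
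\end{equation}
We say that $X$ is \emph{$K$-spread over $Y$} if
\[
\E\big(\PP[X\mid Y]^s\big)\le K^{-s}.
\]

We shall construct random variables one at a time. Suppose that $X$ and $Y$ have been constructed. A \emph{copy of $X$ over $Y$} is a new variable $X'$ whose conditional law, given everything constructed so far, is $\PP(X\in\cdot\mid Y)$. Then $(X',Y)$ has the same law as $(X,Y)$. In particular, for random vertices of $G$:
\begin{equation}\label{eq:adj}
\text{if $u$ is determined by $Y$ and $X\in N(u)$ almost surely, then $X'\in N(u)$ almost surely.}
\end{equation}

\begin{lemma}\label{lem:injective}
Suppose that, in the course of such a construction, we define random vertices $\phi_1,\dots,\phi_h$ in this order. Suppose that $\phi_i$ is a copy of some $X_i$ over some $Y_i$, and that $X_i$ is $K$-spread over $Y_i$. If $K>h^{r+3}$, then $\phi_1,\dots,\phi_h$ are distinct with positive probability.
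\end{lemma}

\begin{proof}
Fix $i$. Let $\pi=\PP(X_i\in\cdot\mid Y_i)$ and $S=\{\phi_1,\dots,\phi_{i-1}\}$, so that $\PP(\phi_i\in S)=\E\,\pi(S)$. By H\"older's inequality,
\[
\pi(S)\le h^{\frac s{1+s}}\Big(\sum_x\pi(x)^{1+s}\Big)^{\frac1{1+s}}.
\]
Also $\E\sum_x\pi(x)^{1+s}=\E(\PP[X_i\mid Y_i]^s)\le K^{-s}$. Since $s/(1+s)=1/(r+2)$, Jensen's inequality gives
\[
\PP(\phi_i\in S)\le(h/K)^{1/(r+2)}<1/h.
\]
A union bound over $i$ completes the proof.
\end{proof}

The next lemma is the key estimate. Its bounds do not depend on the ``history'' $\cH$, which may be arbitrarily complicated.

\begin{lemma}\label{lem:key}
Let $\cH$ be a random variable, and let $w\in V(G)$ and $Y_1,\dots,Y_k$ be functions of $\cH$, where $0\le k\le r$. Let $z,u_1,\dots,u_k$ be random vertices such that
\begin{enumerate}
\item[(i)] given $\cH$, the vertex $z$ is uniform in $N(w)$;
\item[(ii)] given $(\cH,z)$, the vertices $u_1,\dots,u_k$ are independent, and $u_j$ has law $\PP(w\in\cdot\mid Y_j,z)$.
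\end{enumerate}
Write $\mathbf u=(u_1,\dots,u_k)$. Then the following hold.
\begin{enumerate}
\item[(a)] The vertex $z$ is $np^{r+1}$-spread over $(\cH,\mathbf u)$.
\item[(b)] If $z'$ is uniform in $N(z)$ given $(\cH,z,\mathbf u)$, then $z$ is $np^{r+2}$-spread over $(\cH,\mathbf u,z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho_j(x)=\PP(w=x\mid Y_j)$ and $\pi_j(x)=\PP(w=x\mid Y_j,z)$. Since $(w,Y_j)$ is a function of $\cH$, condition (i) shows that $z$ is uniform in $N(w)$ given $(w,Y_j)$. Bayes' formula now gives
\[
\pi_j(x)=\frac{\rho_j(x)\,\mathbf 1_{\{z\in N(x)\}}}{d(x)\,\PP[z\mid Y_j]}\le\frac{R_j}{p}\,\rho_j(x),
\qquad\text{where } R_j=\frac{1/n}{\PP[z\mid Y_j]}.
\]
As $|V(G)|\le n$, inequality \eqref{eq:ratio} gives $\E R_j\le1$. By (i) and (ii),
\begin{equation}\label{eq:joint}
\PP[z,\mathbf u\mid\cH]=\frac1{d(w)}\prod_{j=1}^k\pi_j(u_j)
\le\frac{R_1\cdots R_k}{np^{r+1}}\prod_{j=1}^k\rho_j(u_j).
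\end{equation}
Dividing by $\PP[\mathbf u\mid\cH]$, we obtain
\[
\PP[z\mid\cH,\mathbf u]\le\frac{R_0R_1\cdots R_k}{np^{r+1}},
\qquad\text{where } R_0=\frac{\prod_j\rho_j(u_j)}{\PP[\mathbf u\mid\cH]}.
\]
Each $\rho_j$ is a probability distribution determined by $\cH$, so $\E R_0\le1$ by \eqref{eq:ratio}. Since $(k+1)s\le1$, H\"older's inequality gives
\[
\E\big((R_0R_1\cdots R_k)^s\big)\le\prod_{j=0}^k(\E R_j)^s\le1.
\]
This proves (a).

For (b), note that $\PP[z,\mathbf u,z'\mid\cH]\le\PP[z,\mathbf u\mid\cH]/(pn)$. So \eqref{eq:joint} gives
\[
\PP[z\mid\cH,\mathbf u,z']\le\frac{R_0'R_1\cdots R_k}{np^{r+2}},
\qquad\text{where } R_0'=\frac{n^{-1}\prod_j\rho_j(u_j)}{\PP[\mathbf u,z'\mid\cH]}.
\]
Again $\E R_0'\le1$ by \eqref{eq:ratio}, and the same application of H\"older's inequality finishes the proof.
\end{proof}

\section{The upper bounds}

For a map $\phi$ and a set $U\subseteq V(H)$, we write $\phi(U)$ for the tuple $(\phi(u))_{u\in U}$.

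\begin{proof}[Proof of Theorem~\ref{thm:graded}]
Consider a graph with $n$ vertices and $pn^2$ edges, where $p>h^2n^{-1/(r+2)}$. Then $np^{r+2}>h^{r+3}$. Pass to a subgraph $G$ as in Section~\ref{sec:tools}. Let $V_0,\dots,V_L$ be a graded $r$-layering of $H$.

\medskip\noindent\emph{The construction.}
Fix a vertex $z_{-1}$ of $G$, and let $z_0$ be a uniformly random neighbour of it. We construct vertices $z_1,\dots,z_{L+1}$ and a map $\phi:V(H)\to V(G)$. Write
\[
\cH_i=\big(z_{-1},\dots,z_{i-1},\ \phi(V_0\cup\dots\cup V_{i-2})\big),
\]
where the union is empty for $i\le1$. For $i=0,1,\dots,L$ in turn, carry out the following round.
\begin{enumerate}
\item Choose $z_{i+1}$ uniformly from $N(z_i)$, given everything constructed so far.
\item For each $v\in V_i$ in turn, put $Y_v=(\cH_i,\phi(P(v)))$, and let $\phi(v)$ be a copy of $z_i$ over $(Y_v,z_{i+1})$.
\end{enumerate}
Observe that $\cH_i$ is exactly the list of variables constructed before $z_i$. Observe also that $Y_v$ is a function of $\cH_{i+1}$ for every $v\in V_i$.

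\medskip\noindent\emph{The map $\phi$ is almost surely a homomorphism.}
Since $z_i$ is adjacent to $z_{i+1}$, property \eqref{eq:adj} shows that $\phi$ maps $V_i$ into $N(z_{i+1})$, for every $i$. Let $v\in V_i$ and $u\in P(v)$. The layering is graded, so $u\in V_{i-1}$, and hence $z_i$ is adjacent to $\phi(u)$. As $\phi(u)$ is determined by $Y_v$, property \eqref{eq:adj} shows that $\phi(v)$ is adjacent to $\phi(u)$.

\medskip\noindent\emph{The map $\phi$ is injective with positive probability.}
Fix $v\in V_i$. We apply Lemma~\ref{lem:key}(b) with
\[
\cH=\cH_i,\qquad w=z_{i-1},\qquad z=z_i,\qquad z'=z_{i+1},\qquad\mathbf u=\phi(P(v)),
\]
and with the variables $Y_u$, $u\in P(v)$, as $Y_1,\dots,Y_k$. These are functions of $\cH_i$ because $P(v)\subseteq V_{i-1}$. (When $i=0$ we have $k=0$.)

Condition (i) and the hypothesis on $z'$ hold by the choice of the walk. For (ii), recall that the vertices $\phi(u)$ with $u\in V_{i-1}$ are constructed one by one just after $z_i$. Given everything before it, $\phi(u)$ has law $\PP(z_{i-1}\in\cdot\mid Y_u,z_i)$, which is determined by $(\cH_i,z_i)$. So, given $(\cH_i,z_i)$, these vertices are independent and have the required laws.

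The lemma shows that $z_i$ is $np^{r+2}$-spread over $(Y_v,z_{i+1})$. This holds for every $i$ and every $v\in V_i$. By Lemma~\ref{lem:injective}, $\phi$ is injective with positive probability, so $G$ contains $H$.
\end{proof}

With three layers, a single random edge can replace the walk, and this saves one factor of $p$.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Consider a graph with $n$ vertices and $pn^2$ edges, where $p>h^2n^{-1/(r+1)}$. Then $np^{r+1}>h^{r+3}$. Pass to a subgraph $G$ as in Section~\ref{sec:tools}. Let $(A,B)$ be a bipartition of $H$, and let $V_0,V_1,V_2$ be an $r$-layering. Put $A_i=A\cap V_i$ and $B_i=B\cap V_i$.

\medskip\noindent\emph{The construction.}
Let $(x,y)$ be a uniformly random ordered pair of adjacent vertices of $G$. Given either of $x$ and $y$, the other is a uniform neighbour of it. Define $\phi$ on $V_0$, then on $V_1$, then on $V_2$, as follows.
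\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{ll}
v\in A_0\cup A_1:&\phi(v)\text{ is a copy of $x$ over }\big(y,\phi(P(v))\big);\\
v\in B_0\cup B_1:&\phi(v)\text{ is a copy of $y$ over }\big(x,\phi(P(v))\big);\\
v\in A_2:&\phi(v)\text{ is a copy of $x$ over }\big(y,\phi(A_0),\phi(P(v))\big);\\
v\in B_2:&\phi(v)\text{ is a copy of $y$ over }\big(x,\phi(B_0),\phi(P(v))\big).
\end{array}
\]
Each of these conditional laws depends only on $x$, $y$ and earlier layers. Hence the joint law does not depend on the order used within a layer.

\medskip\noindent\emph{The map $\phi$ is almost surely a homomorphism.}
By \eqref{eq:adj}, $\phi$ maps $A$ into $N(y)$ and $B$ into $N(x)$. If $v\in A$ and $u\in P(v)$, then $u\in B$, so $x$ is adjacent to $\phi(u)$. By \eqref{eq:adj} again, $\phi(v)$ is adjacent to $\phi(u)$. The case $v\in B$ is symmetric.

\medskip\noindent\emph{The map $\phi$ is injective with positive probability.}
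By Lemma~\ref{lem:injective} and symmetry, it is enough to show that, for each $v\in A$, the vertex $x$ is $np^{r+1}$-spread over the variables used to define $\phi(v)$. We apply Lemma~\ref{lem:key}(a) with $w=y$, $z=x$ and $\mathbf u=\phi(P(v))$.

Suppose first that $v\in A_0\cup A_1$. Then $P(v)\subseteq B_0$, so the images of the parents of $v$ are conditionally independent copies of $y$ over $x$. The lemma applies with $\cH=y$ and all $Y_j$ constant. It shows that $x$ is $np^{r+1}$-spread over $(y,\phi(P(v)))$.

Suppose next that $v\in A_2$, and take $\cH=(y,\phi(A_0))$. Given $y$, the tuple $\phi(A_0)$ is independent of $x$, so (i) holds. Every $u\in P(v)$ lies in $B_0\cup B_1$, so $P(u)\subseteq A_0$. Thus $Y_u=\phi(P(u))$ is a function of $\cH$, and $\phi(u)$ is a copy of $y$ over $(Y_u,x)$. We may suppose that $A_0$ is embedded first. Then the law of each such $\phi(u)$, given everything before it, is determined by the earlier variables $(\cH,x)$. This gives (ii). The lemma shows that $x$ is $np^{r+1}$-spread over $(y,\phi(A_0),\phi(P(v)))$, as required.
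\end{proof}

\section{An open question}

Theorems~\ref{thm:lower} and~\ref{thm:three} match for a simple reason. In the upper bound, we give each side of $H$ one extra common neighbour, so that any set of parents has a common neighbour. The lower bound shows that the cost of this extra vertex cannot be avoided, even though the vertex is not part of $H$. It is natural to ask whether this is the only correction that Erd\H{o}s's conjecture needs.

\begin{question}
Does every $r$-degenerate bipartite graph $H$ satisfy $\ex(n,H)=O(n^{2-1/(r+1)})$?
\end{question}

By Theorem~\ref{thm:lower}, this exponent would be best possible for every $r\ge2$.

\end{document}
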